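# Hecke algebras of arbitrary level and smooth representations for Kac-Moody groups over local fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hecke algebras of a split Kac-Moody group over a non-Archimedean local field were known for the Iwahori subgroup and for certain larger subgroups. We construct them for all principal congruence subgroups, and assemble them into one convolution algebra. Its modules yield a category of smooth representations, which is the usual one for reductive groups. In this category we prove the Borel-Casselman equivalence, a decomposition by cuspidal support, and an irreducibility criterion for principal series with arbitrary ramification.

## 1 Introduction

### 1.1 The reductive case

Let $G$ be a split reductive group over a non-Archimedean local field $\mathcal K$. Call *levels* the Iwahori subgroup $K_I$ and the principal congruence subgroups $K_n$, $n\ge1$. A smooth complex representation $V$ of $G$ amounts to the spaces $V^\Gamma$, where $\Gamma$ runs over the levels, together with the operators $V^{\Gamma'}\to V^\Gamma$ given by the double cosets $\Gamma g\Gamma'$. Three theorems organize these representations.

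- The representations generated by $V^{K_I}$ form a category equivalent to the modules over the Iwahori-Hecke algebra [Bor76, Cas80, Ber84].
- Every irreducible representation has a cuspidal support, unique up to conjugation [BZ77].
- The principal series of a regular character $\chi$ is irreducible if and only if $\chi\circ\alpha^\vee\ne|\cdot|$ for all coroots $\alpha^\vee$ [Rod81].

### 1.2 The Kac-Moody case

Now let $G$ be a split Kac-Moody group over $\mathcal K$. Convolution takes place on the Cartan semigroup $G^+=\bigsqcup_{\lambda\text{ dominant}}Kt_\lambda K$. The spherical Hecke algebra was constructed in [BK11, GR14]. The Iwahori-Hecke algebra $\mathcal H$ was constructed in [BKP16, BGR16]; it embeds in the Bernstein-Lusztig-Hecke algebra ${}^{\mathrm{BL}}\mathcal H$. Parahoric subgroups of finite type are treated in [AH19].

Hébert introduced the principal series modules $I_\tau$ of these algebras in [Héb22], and studied them further in [Héb20, Héb21]. He asked for a notion of smooth representation of $G$ related to these modules [Héb22, §6], [Héb23, §1.1]. The usual definition is not available. When $G$ is not reductive, no group topology makes $K_I$ compact and open [AH19], and the congruence subgroups do not define a group topology [Héb23]. For loop groups, Gaitsgory and Kazhdan developed a different theory, based on pro-vector spaces [GK04].

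To our knowledge, no Hecke algebra on $G^+$ has been constructed for a subgroup smaller than $K_I$. The congruence subgroups $K_n$ have infinite index in $K_I$, so their Hecke algebras cannot be obtained from $\mathcal H$ by a finite averaging. We construct them here.

Let $G^\circ\subset G^+$ be the union of the $Kt_\lambda K$ for which $\lambda$ has a finite stabilizer in the Weyl group. For two levels $\Gamma,\Gamma'$, let $\mathbf H(\Gamma,\Gamma')$ be the complex span of the functions $\mathbb 1_{\Gamma g\Gamma'}$, where $g\in G^+$ if $\Gamma=\Gamma'$ and $g\in G^\circ$ otherwise.

**Theorem 1** (see Theorem 3.4). *For $\phi\in\mathbf H(\Gamma_1,\Gamma_2)$ and $\psi\in\mathbf H(\Gamma_2,\Gamma_3)$, the sum*
$$(\phi*\psi)(x)=\sum_{y\in G/\Gamma_2}\phi(y)\psi(y^{-1}x)$$
*has finitely many nonzero terms and defines an element of $\mathbf H(\Gamma_1,\Gamma_3)$. In particular, for every $n\ge1$, the finitely supported functions on $K_n\backslash G^+/K_n$ form an associative algebra.*

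Thus $\mathbf H=\bigoplus\mathbf H(\Gamma,\Gamma')$ is an algebra, and its modules have the form $M=\bigoplus_\Gamma M^\Gamma$. Call $M$ *negligible* if $\mathbb 1_{\Gamma t_\lambda\Gamma}$ is locally nilpotent on $M^\Gamma$ for every level $\Gamma$ and every dominant $\lambda$ with finite stabilizer. We define $\mathrm{Rep}(G)$ as the quotient of the category of $\mathbf H$-modules by the negligible ones. For reductive $G$, this is the category of smooth representations.

For each standard Levi subgroup $L_J$ of finite type, we construct an exact Jacquet functor $r_J$ and an exact parabolic induction functor $i_J$. They relate $\mathrm{Rep}(G)$ to the smooth representations of the reductive group $L_J$. We then prove analogues of the three theorems above.

**Theorem 2** (see Theorem 5.1 and Corollary 5.2). *The objects of $\mathrm{Rep}(G)$ generated by their Iwahori-fixed vectors form a Serre subcategory, equivalent to the category of all ${}^{\mathrm{BL}}\mathcal H$-modules. The unramified principal series $i_\emptyset(\tau)$ corresponds to $I_\tau$. In particular, one is irreducible if and only if the other is.*

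Call $M$ *locally finite* if the operators in the definition of negligible modules act locally finitely on each $M^{K_n}$.

**Theorem 3** (see Theorem 6.3). *Every locally finite module decomposes in $\mathrm{Rep}(G)$ as a direct sum indexed by the conjugacy classes of pairs $(L_J,\sigma)$, where $L_J$ has finite type and $\sigma$ is irreducible and cuspidal. A locally finite simple object is a quotient of $i_J(\sigma)$ for exactly one class of such pairs, and every class occurs.*

**Theorem 4** (see Theorem 6.4). *Let $\chi$ be a smooth character of the torus. Then $i_\emptyset(\chi)$ is irreducible if and only if its only $\mathbf H$-endomorphisms are the scalars and $\chi\circ\alpha^\vee\neq|\cdot|$ for every real coroot $\alpha^\vee$. The first condition holds when $\chi$ is regular.*

Theorem 4 extends two criteria of [Héb22, §4.3] from unramified characters at the Iwahori level to all characters and all levels.

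**Framework.** The Kac-Moody matrix and the residue characteristic are arbitrary. The objects of $\mathrm{Rep}(G)$ are modules over a convolution algebra of $G$; we do not claim that $G$ itself acts on them. The decomposition of Theorem 3 is proved only for locally finite modules.

The finiteness statements we take from the theory of masures are those of [GR14] at the spherical level. Our use of dominant double cosets follows the reductive theory of Howe, Casselman, Bernstein and Bushnell-Kutzko [How85, Cas95, Ber84, BuK98]. Proposition 6.2 is a partial analogue of the geometric lemma of [BZ77], and the last step of Theorem 4 follows [Héb22].

**Organization of the paper.** Section 2 introduces the congruence subgroups. Section 3 proves Theorem 1. Section 4 constructs the functors $r_J$ and $i_J$. Section 5 proves Theorem 2, and Section 6 proves Theorems 3 and 4.

## 2 Congruence subgroups of Kac-Moody groups

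We first state the known results that we use. We then define $K_n$ and study the action of dominant elements.

### 2.1 Notation and recollections

Fix a root generating system with dual lattices $X,Y$, and with free families of simple roots $(\alpha_s)_{s\in\mathscr S}$ and simple coroots $(\alpha_s^\vee)_{s\in\mathscr S}$. Let $W$ be the Weyl group, $\Phi$ the set of real roots, $Y^{++}$ the set of dominant cocharacters, and $Y^+=W.Y^{++}$. Fix $\rho\in X\otimes\mathbb Q$ with $\rho(\alpha_s^\vee)=1$ for all $s$.

A subset $J\subset\mathscr S$ is *spherical* if $W_J$ is finite. We then write $w_J$ for its longest element, and $\Pi_J\subset\Phi_J$ for its simple roots and its roots. The *type* of $\lambda\in Y^{++}$ is $\{s\mid\alpha_s(\lambda)=0\}$. We call $\lambda$ spherical if its type is. This happens exactly when $\lambda$ is interior to the Tits cone [Kac90, Proposition 3.12].

Let $\mathcal O$ be the ring of integers of $\mathcal K$, $\varpi$ a uniformizer and $q$ the residue cardinality. Let $G$ be Tits's Kac-Moody group over $\mathcal K$, with subgroups $T$, $U_\alpha$, $U^\pm$ and $B^\pm=TU^\pm$. Set $t_\lambda=\lambda(\varpi^{-1})$. A *dominant element* is a $t_\lambda$ with $\lambda\in Y^{++}$.

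Let $T_0=\mathbf T(\mathcal O)$, and let $T_n$ be its congruence subgroup of level $n$. Let $n_w$ be the standard lift of $w\in W$, and $N_0=\bigsqcup_w n_wT_0$. The Chevalley involution inverts $T$ and exchanges $U^+$ and $U^-$. The statement obtained by exchanging signs in this way is called the *mirror* statement.

**(A) Structure** [Rém02, Mar18]. The Bruhat and Birkhoff decompositions hold, and $U^-\times T\times U^+\to G$ is injective. The group $U_w=U^+\cap n_wU^-n_w^{-1}$ is the product of the $\ell(w)$ groups $U_\alpha$ with $\alpha>0>w^{-1}\alpha$, and
$$U^+=U_w\cdot(U^+\cap n_wU^+n_w^{-1}).$$
For spherical $J$, the group $L_J=\langle T,U_\alpha\mid\alpha\in\Phi_J\rangle$ is split reductive. The parabolic subgroups are $P_J^\pm=L_J\ltimes R_J^\pm$, where $R_J^\pm=U^\pm\cap n_{w_J}U^\pm n_{w_J}^{-1}$.

**(B) Coordinates** [Rou16, §3], [Mar18, §8.5]. Let $\bigoplus_\nu\mathcal U^+_\nu$ be Tits's $\mathbb Z$-form of the enveloping algebra of $\mathfrak n^+$. There is a group scheme $\mathfrak U$ over $\mathbb Z$ such that $\mathfrak U(R)$ is a group of units $u=\sum u_\nu$ of $\prod_\nu\mathcal U_\nu^+\otimes R$, and $U^+\subset\mathfrak U(\mathcal K)$.

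Fix an ordered $\mathbb Z$-basis $(b)$ of $\mathfrak n^+_{\mathbb Z}$ made of root vectors, with real or imaginary roots $\alpha_b$. Every $u\in\mathfrak U(R)$ is uniquely an ordered product of twisted exponentials $[\exp](c_b(u)b)$, functorially in $R$. One has $c_b(tut^{-1})=\alpha_b(t)c_b(u)$. The elements whose coordinates of height at most $h$ vanish form a normal subgroup. The coordinates indexed by $\Phi_J$ vanish on $R_J^+$.

For $n\geq0$, let $U_n^+$ be the group of $u\in U^+$ with all $c_b(u)\in\varpi^n\mathcal O$. Equivalently, $u_\nu\in\varpi^n\,\mathcal U_\nu^+\otimes\mathcal O$ for all $\nu\ne0$. It is normal in $U_0^+$. Define $U_n^-$ in the same way, and put $U_{w,n}=U_w\cap U_n^+$ and $R_{J,n}^\pm=R_J^\pm\cap U_n^\pm$. The $U_{w,n}$ are compact open subgroups of $U_w$.

**(C) Highest weight modules** [Rou16, Mar18]. For dominant $\Lambda\in X$, the maximal integrable module of highest weight $\Lambda$ has the $\mathbb Z$-form $\mathcal U^-v_\Lambda$. Extending scalars gives a $G$-module $V(\Lambda)$ with a lattice $V(\Lambda)_{\mathcal O}$. An element $u\in U^\pm$ acts by $\sum u_\nu$. If all $\Lambda(\alpha_s^\vee)\geq\mathrm{ht}(\nu)$, then $x\mapsto xv_\Lambda$ is injective on $\mathcal U^-_\nu$.

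**(D) Decompositions** [GR08, Rou16, BGR16]. Let $K$ and $K_I$ be the fixators of the origin and of the fundamental local chamber of the masure. Then
$$K=N_0U_0^+U_0^-=N_0U_0^-U_0^+=\bigsqcup_wK_In_wK_I,\qquad G=\bigcup_wB^\pm n_wK_I,$$
and $T_0U_0^+\subset K_I\subset U_1^-T_0U_0^+$. Moreover $|K_In_wK_I/K_I|=q^{\ell(w)}$, so $K$ commensurates $K_I$. The set $G^+=\bigsqcup_{\lambda\in Y^{++}}Kt_\lambda K$ is a semigroup.

**(E) Spherical finiteness** [GR14, §2 and 5.2]. For dominant $t,t'$ and $g\in G$, the sets
$$KtK\cap gKt'^{-1}K,\qquad KtK\cap U^+gK,\qquad Kt^{-1}K\cap U^-gK$$
are finite modulo $K$ on the right. The last two statements are mirror to each other. Since $G=B^\pm K$, finiteness persists when the two sets being intersected are translated on the left by arbitrary elements of $G$.

**(F) The Iwahori-Hecke algebra** [BGR16, §§5-6]. The algebra $\mathcal H=\mathbf H(K_I,K_I)$ is the subalgebra $\bigoplus_w\mathbb C[Y^+]H_w$ of ${}^{\mathrm{BL}}\mathcal H=\bigoplus_w\mathbb C[Y]H_w$. For $\lambda\in Y^{++}$, one has $\mathbb 1_{K_It_\lambda K_I}=q^{\rho(\lambda)}Z^\lambda$.

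### 2.2 Iwahori factorizations

Let $\mathbf V$ be the direct sum of all the $V(\Lambda)$ and of their twists by the Chevalley involution. By (D), $K$ preserves the lattice $\mathbf V_{\mathcal O}$. We define $K_n$ as the kernel of the action of $K$ on $\mathbf V_{\mathcal O}/\varpi^n\mathbf V_{\mathcal O}$. It is normal in $K$, and $K_0=K$. The *levels* are $K_I$ and the $K_n$ with $n\ge1$.

**Lemma 2.1.**

1. *For $n\ge1$, $K_n=U_n^-T_nU_n^+=U_n^+T_nU_n^-$. Moreover $K_1\subset K_I=U_1^-T_0U_0^+$ and $K\cap B^\pm=T_0U_0^\pm$.*
2. *For $n\ge0$, $U_n^+=U_{w,n}\cdot(U_n^+\cap n_wU_n^+n_w^{-1})$. The mirror statement also holds.*
3. *One has $K=\bigcup_wU_0^-K_1n_wT_0U_0^+=\bigcup_wU_0^-U_{w,1}n_wT_0U_0^+$.*

*Proof.* The group $K_n$ contains $U_n^\pm$ and $T_n$. Suppose that $g=u^-tu^+\in K_n$, with $t\in T_0$ if $n=0$. We claim that $u^\pm\in U_n^\pm$ and $t\in T_n$. Indeed, $gv_\Lambda=\Lambda(t)\sum u_\nu^-v_\Lambda$. The dominant weights generate $X$, so $t\in T_n$. Taking $\Lambda$ large gives $u^-\in U_n^-$, by (C). Hence $u^+\in K_n$, and the lowest weight vectors give $u^+\in U_n^+$.

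If $g\in K\cap B^+$, then $g$ preserves each $\mathcal Ov_\Lambda$, so its torus component lies in $T_0$. The claim gives $K\cap B^+=T_0U_0^+$, and the mirror statement follows.

Let $\Lambda$ be regular and $n\geq1$. For $g\in K_n$, the coefficient of $v_\Lambda$ in $gv_\Lambda$ is nonzero. By the Birkhoff decomposition $g\in U^-TU^+$, which proves the factorization of $K_n$. By (D), the stabilizer in $K$ of the line of $v_\Lambda$ modulo $\varpi$ is exactly $K_I$. So $K_1\subset K_I$, and (1) follows.

For (2), decompose $u\in U_n^+$ as in (A) and apply the claim to $n_w^{-1}un_w$. For (3), assertions (D) and (1) give $K=\bigcup U_0^-n_wK_I$ and $n_wK_I=K_1n_wT_0U_0^+$. Then apply (1) and (2) to $K_1n_w$. ∎

Let $\Gamma$ be a level and $\Gamma^\pm=\Gamma\cap U^\pm$. For dominant $t$ we obtain
$$U^-\Gamma\cap U^+\Gamma=\Gamma,\qquad t^{-1}\Gamma^+t\subset\Gamma^+,\qquad t\Gamma^-t^{-1}\subset\Gamma^-.\tag{2.1}$$
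Let $L=L_J$ with $J$ spherical, and set $\Gamma_L=\Gamma\cap L$ and $\Gamma_J^\pm=\Gamma\cap R_J^\pm$. Lemma 2.1(2) for $w_J$ gives
$$\Gamma=\Gamma_J^-\Gamma_L\Gamma_J^+=\Gamma_J^+\Gamma_L\Gamma_J^-.\tag{2.2}$$
Put $L_0=\mathbf L(\mathcal O)\subset K$. For $n\geq1$, the group $L_n=K_n\cap L$ is the principal congruence subgroup of $L_0$, and $K_I\cap L$ is an Iwahori subgroup of $L$. The Iwasawa decomposition of $L$ gives $P_J^\pm\cap K=L_0U_0^\pm=L_0R_{J,0}^\pm$.

### 2.3 Spherical dominant elements

**Lemma 2.2.** *Let $t=t_\lambda$ be dominant of spherical type $J$, and let $n\geq1$. The following statements and their mirrors hold.*

1. *The group $U_0^+\cap tU_n^+t^{-1}$ has finite index in $U_0^+$.*
2. *One has $t^{-n}R_{J,0}^+t^n\subset U_n^+$. For each $u\in R_J^+$, $t^{-a}ut^a\in U_n^+$ for all large $a$.*
3. *One has $K\cap t^{-1}Kt\subset FU_0^-K_n$ for some finite set $F\subset K$.*

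*Proof.* An element of the Tits cone is negative on only finitely many positive roots. Since $\lambda$ is interior, there is therefore $\varepsilon>0$ with $\alpha(\lambda)\geq\varepsilon\,\mathrm{ht}(\alpha)$ for all positive roots $\alpha\notin\Phi_J$, real or imaginary. Also $c_b(t^{-1}ut)=\varpi^{\alpha_b(\lambda)}c_b(u)$.

For large $h$, the group in (1) thus contains every $u\in U_0^+$ whose coordinates of height at most $h$ lie in $\varpi^n\mathcal O$. By (B), these form a subgroup of finite index.

The first assertion of (2) follows from $\alpha(\lambda)\ge1$ for $\alpha\notin\Phi_J$. Any $u\in U^+$ is a finite product of root elements, so it is $T$-conjugate into $U_0^+$. Hence $c_b(u)$ has valuation at least $-C\,\mathrm{ht}(\alpha_b)$ for some $C$. This gives the second assertion.

For (3), write $\gamma\in K\cap t^{-1}Kt$ as $mu^+u^-$, with $m\in n_wT_0$ and $u^\pm\in U_0^\pm$. Since $tu^-t^{-1}\in K$, we get $t_{w^{-1}\lambda-\lambda}\cdot tu^+t^{-1}\in K\cap B^+$. Hence $w\in W_J$ and $u^+\in t^{-1}U_0^+t$. By (1), the product $mu^+$ takes finitely many values modulo $K_n$. ∎

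**Lemma 2.3.** *One has $G^+G^\circ\cup G^\circ G^+\subset G^\circ$.*

*Proof.* Let $V=V(\Lambda)$ with $\Lambda$ regular. The element $t_\lambda$ acts on the weight $\mu$ by $\varpi^{-\mu(\lambda)}$. So every $g\in G^+$ is *bounded*: $gV_{\mathcal O}\subset\varpi^{-c}V_{\mathcal O}$ for some $c$. Call $g$ *compact* if $gV_{\mathcal O}$ has finite image in $V/\varpi^nV_{\mathcal O}$ for every $n$.

Let $\lambda$ be dominant of type $J$. Then $t_\lambda$ is compact if and only if, for each $n$, only finitely many weights satisfy $\mu(\lambda)>-n$. If $W_J$ is infinite, the weights $W_J\Lambda$ show that this fails. If $W_J$ is finite, the condition bounds the coefficients of $\Lambda-\mu$ outside $J$. It then leaves finitely many $J$-dominant weights, hence finitely many weights.

So $G^\circ$ is the set of compact elements of $G^+$. A product of a bounded element and a compact element, in either order, is compact. ∎

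## 3 Hecke algebras of arbitrary level

The groups $U^-$ and $kU^+k^{-1}$, for $k\in K$, are transversal up to a finite-dimensional error. We make this precise, and then apply it to the stabilizers occurring in a convolution product.

### 3.1 Transversality

**Lemma 3.1.** *Let $k\in K$ and $n\ge1$.*

1. *There are $u^\pm\in U_0^\pm$ and $w\in W$ such that $K_nk\subset U_n^-u^-C_wu^+U_n^+$, where $C_w=T_0U_{w,0}n_w$.*
2. *The images of $U_0^-$ and $kU_0^+k^{-1}$ in $K/K_n$ have finite intersection.*

*Proof.* Write $k=u^-xn_wt_0u^+$ as in Lemma 2.1(3). Then $K_nk=U_n^-u^-T_n\,xU_n^+n_w\,t_0u^+$. By Lemma 2.1(2), $U_n^+n_w\subset U_{w,n}n_wU_n^+$. This proves (1).

For (2), we may assume $k=xn_w$. The image of $Z=U_0^-\cap n_wU^-n_w^{-1}$ has finite index in the image of $U_0^-$. Since $x\in n_wU_0^-n_w^{-1}$, we have $k^{-1}Zk\subset U_0^-$. By (2.1), the image of $Z$ meets that of $kU_0^+k^{-1}$ trivially. ∎

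### 3.2 Stabilizers

Fix a level $\Gamma$. Define $n$ by $\Gamma=K_n$, or $n=1$ if $\Gamma=K_I$. A *left datum* for $\Gamma$ is a pair $(A,g)$ of one of the following kinds:

- (I) $A$ is a level and $g\in G^\circ$;
- (II) $A=\Gamma$ and $g\in G^+$;
- (III) $A=\Omega R_J^-$, with $J$ spherical and $\Omega$ a compact open subgroup of $L_J$, and $g\in G$.

A *right datum* $(A',h)$ is defined in the same way, with $R_J^+$ in place of $R_J^-$. Put $D=g^{-1}Ag$ and $D'=hA'h^{-1}$.

**Lemma 3.2.** *There is $k_1\in K$ such that $D_1=k_1Dk_1^{-1}$ has the following properties.*

- *(a) $D_1\cap U_n^-$ has finite index in $U_n^-$.*
- *(b) If $\Gamma=K_n$, then $D_1\cap K\subset FU_0^-K_n$ for a finite set $F$.*
- *(c) If $A$ is a level, then $D_1\supset t^{-1}K_lt$ for some $l$ and some dominant $t$.*

*The mirror properties hold for $D_2=k_2^{-1}D'k_2$, for some $k_2\in K$. Moreover:*

- *(d) If $\Gamma=K_I$, then $(D'\cap K)K_1$ is commensurable with $K_I$.*

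*Proof.* In cases (I) and (II), write $g=ktk_1$ with $k\in K$ and $t$ dominant. If $K_l\subset A$, then $t^{-1}K_lt\subset D_1\subset t^{-1}Kt$. This gives (c).

In case (I), (a) and (b) follow from Lemma 2.2(1) and (3). In case (II), $D_1\supset t^{-1}K_nt\supset U_n^-$. If moreover $\Gamma=K_n$, then $D_1=t^{-1}K_nt\subset K_nU^-$, which gives (b).

In case (III), write $g=pk_1$ with $p\in P_J^-$. Then $D_1=\Omega'R_J^-$ for a conjugate $\Omega'$ of $\Omega$. This group contains a subgroup of finite index of $U_0^-$, and $D_1\cap K\subset L_0U_0^-$.

The proofs for $D'$ are the same. In cases (I) and (III), they show that $(D_2\cap K)K_1$ is commensurable with $U_0^+K_1$, hence with $K_I$. In case (II) with $\Gamma=K_I$, the group $D_2$ is commensurable with $tK_It^{-1}$. Since $U_0^+\subset tK_It^{-1}\subset K_1B^+$, we have $U_0^+\subset K\cap tK_It^{-1}\subset K_I$, and the same conclusion holds. As $K$ commensurates $K_I$, this proves (d). ∎

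### 3.3 Finiteness of convolution

**Proposition 3.3.** *Assume that at least one of $A,A'$ is a level. Then:*

1. *$D\Gamma D'$ is a finite union of $(D,D')$-double cosets;*
2. *$(D\Gamma\cap D'\Gamma)/\Gamma$ is finite.*

*Proof.* (1) If $\Gamma=K_I$, then by (d) it is a finite union of sets $K_1a(K_I\cap D')$. So in all cases it suffices to show that $D_1K_nkD_2$ is a finite union of double cosets, for every $k\in K$. By Lemma 3.1(1) and property (a), this set is contained in finitely many sets
$$D_1v^-C_wv^+D_2,\qquad v^\pm\in U_0^\pm.$$
Suppose that $A$ is a level; the other case is the mirror one. Take $t,l$ as in (c). Since $U_w$ involves finitely many roots, $t\,T_NU_{w,N}\,t^{-1}\subset K_l$ for large $N$. The element $tv^-t^{-1}$ lies in $K$, so it normalizes $K_l$. Hence $v^-T_NU_{w,N}(v^-)^{-1}\subset D_1$. As $C_w$ is a finite union of cosets $T_NU_{w,N}c$, this proves (1).

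(2) We first project to $G/K$. If $A$ is a level, $DK$ is contained in a left translate of some $KtK$. Otherwise it is contained in finitely many left translates of sets $U^-g'K$. Similarly, $D'K$ is contained in a translate of some $Kt'^{-1}K$, or in finitely many translates of sets $U^+g'K$. By (E), $D\Gamma\cap D'\Gamma$ has finite image in $G/K$.

It remains to bound the fibers. Let $y=d\gamma=d'\gamma'$, with $d\in D$, $d'\in D'$ and $\gamma,\gamma'\in\Gamma$. Translating the fiber through $y$ by $y^{-1}$ gives
$$\big(\gamma^{-1}(D\cap K)\Gamma\ \cap\ \gamma'^{-1}(D'\cap K)\Gamma\big)/\Gamma .$$
If $\Gamma=K_I$, this set is finite by (d). Suppose $\Gamma=K_n$, and work in the group $K/K_n$. By (b), the two sets are covered by finitely many left cosets of a conjugate of the image of $U_0^-$, respectively of $U_0^+$. Two such cosets meet in the empty set or in a coset of the intersection of the two subgroups. That intersection is finite by Lemma 3.1(2). ∎

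For spherical $J$, let $\mathcal X_J(\Gamma)$ be the span of the functions $\mathbb 1_{R_J^-g\Gamma}$, and let $\mathcal Y_J(\Gamma)$ be the span of the functions $\mathbb 1_{\Gamma gR_J^+}$, for $g\in G$. Set $\mathcal X_J=\bigoplus_\Gamma\mathcal X_J(\Gamma)$ and $\mathcal Y_J=\bigoplus_\Gamma\mathcal Y_J(\Gamma)$. The group $L_J$ acts on $\mathcal X_J$ by left translation and on $\mathcal Y_J$ by right translation. Since $G=R_J^-L_JK=KL_JR_J^+$, these double cosets have compact open stabilizers in $L_J$.

**Theorem 3.4.** *Convolution makes $\mathbf H$ an associative algebra, whose structure constants are non-negative integers. It makes $\mathcal X_J$ a right $\mathbf H$-module and $\mathcal Y_J$ a left $\mathbf H$-module, and these actions commute with $L_J$. All the sums involved are finite.*

Here products of functions whose middle levels differ are zero.

*Proof.* It suffices to consider $\mathbb 1_{Ag\Gamma}*\mathbb 1_{\Gamma hA'}$, for data as in Proposition 3.3. Its support is $gD\Gamma D'h$, a finite union of $(A,A')$-double cosets. Each of them contains some $g\gamma h$ with $\gamma\in\Gamma$. After replacing $h$ by $\gamma h$, the value at that point is $|(D\Gamma\cap D'\Gamma)/\Gamma|$, which is finite.

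By Lemma 2.3, the required support conditions in $G^+$ and $G^\circ$ hold. Associativity follows by interchanging sums of non-negative terms. ∎

## 4 Smooth representations and parabolic functors

We define $\mathrm{Rep}(G)$ and compute its Jacquet functors by localization. We then construct parabolic induction.

### 4.1 The category $\mathrm{Rep}(G)$

The functions $e_\Gamma=\mathbb 1_\Gamma\in\mathbf H(\Gamma,\Gamma)$ are orthogonal idempotents. A *module* is a left $\mathbf H$-module $M$ equal to the direct sum of the spaces $M^\Gamma=e_\Gamma M$. For dominant $t$, write $\Theta_t=\mathbb 1_{\Gamma t\Gamma}$; the level will be clear from the context.

Thus $M$ is negligible if $\Theta_z$ is locally nilpotent on every $M^\Gamma$, for every spherical dominant $z$. Negligible modules form a Serre subcategory, and $\mathrm{Rep}(G)$ is the quotient category.

If $G$ is reductive, then $G^\circ=G$ and $z=1$ is spherical, so only $0$ is negligible. The $C_c(G/\Gamma)$ are finitely generated projective generators of the category of smooth representations, and $\mathbf H$ describes the morphisms between them. So $\mathrm{Rep}(G)$ is that category.

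We use the following facts about smooth representations of a split reductive group $L$ [Bor76, Ber84, Cas95, Ren10]. Let $\mathcal H(L,L_n)$ be its Hecke algebra, with $L_n$ of volume $1$.

- **(R1)** The representations generated by their Iwahori-fixed vectors form a Serre subcategory.
- **(R2)** So do those generated by their $L_n$-fixed vectors. On the latter, $V\mapsto V^{L_n}$ is an equivalence onto the $\mathcal H(L,L_n)$-modules.
- **(R3)** A representation $V$ is cuspidal if and only if $\mathbb 1_{L_nt_\lambda L_n}$ is locally nilpotent on $V^{L_n}$, for all $n\geq1$ and all $L$-dominant noncentral $\lambda$. Every representation is canonically the direct sum of a cuspidal part and a part with no nonzero cuspidal subquotient. A cuspidal representation on which the center acts locally finitely is a sum of subrepresentations of finite length, each having a single irreducible constituent up to isomorphism.
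- **(R4)** Let $L$ have semisimple rank one, with coroot $\alpha^\vee$ and reflection $s$. The normalized principal series of $\chi$ is reducible if $\chi\circ\alpha^\vee=|\cdot|^{\pm1}$. Otherwise it is isomorphic to that of $s\chi$.

### 4.2 Jacquet functors

Fix a spherical $J$ and a dominant $z$ of type $J$. Write $L=L_J$ and $R^\pm=R_J^\pm$. Then $z$ is central in $L$. For a level $\Gamma$, set $\xi=\mathbb 1_{R^-\Gamma}$ and $\eta=\mathbb 1_{\Gamma R^+}$. For dominant $t,t'$ we have
$$\Theta_t*\Theta_{t'}=\Theta_{tt'},\qquad\xi*\Theta_t=\mathbb 1_{R^-\Gamma_Lt\Gamma},\qquad\Theta_t*\eta=\mathbb 1_{\Gamma t\Gamma_LR^+}.\tag{4.1}$$
Indeed, (2.1) and (2.2) give the supports. The values at $tt'$, $t$ and $t$ respectively count, up to translation, a nonempty subset of $(U^-\Gamma\cap U^+\Gamma)/\Gamma$, which is a single point. In particular $\xi*\Theta_z=z\xi$ and $\Theta_z*\eta=\eta z$.

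**Proposition 4.1.** *The maps $\phi\mapsto z^{-a}(\xi*\phi)$ and $\phi\mapsto(\phi*\eta)z^{-a}$, for $a\geq0$, induce isomorphisms*
$$\varinjlim\,(e_\Gamma\mathbf H,\ \Theta_z*\cdot)\simeq\mathcal X_J^{\Gamma_L},\qquad\varinjlim\,(\mathbf He_\Gamma,\ \cdot*\Theta_z)\simeq\mathcal Y_J^{\Gamma_L}.$$

*Proof.* We prove the first statement; the second has the same proof with the sides exchanged. Fix a level $\Gamma'\supset K_l$. Choose representatives $h\in LK$ of the double cosets $R^-\Gamma_L\backslash G/\Gamma'$.

By the Cartan decomposition of $L$, for large $a$ we have $z^ah\in L_0\,tz^l\,K$ with $t$ dominant. Hence $z^ah\in G^\circ$. By Lemma 2.2(2), also $(z^ah)^{-1}R^+_{J,0}\,z^ah\subset K_l$. It follows from (2.2) that $R^-\Gamma z^ah\Gamma'=R^-\Gamma_Lz^ah\Gamma'$. Therefore
$$\xi*\mathbb 1_{\Gamma z^ah\Gamma'}\in\mathbb Z_{>0}\cdot z^a\,\mathbb 1_{R^-\Gamma_Lh\Gamma'}\qquad(a\gg0).\tag{4.2}$$
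This proves surjectivity.

Let $\phi\in\mathbf H(\Gamma,\Gamma')$ satisfy $\xi*\phi=0$, and let $g$ lie in its support. Apply Proposition 3.3(2) to the level $\Gamma'$ and the data $(\Gamma,g)$ and $(\Gamma_LR^+,g^{-1})$. Both $D$ and $D'$ contain $g^{-1}\Gamma_J^+g$, so $\Gamma_J^+g\Gamma'/\Gamma'$ is finite. Moreover $\Gamma z^a\Gamma g\Gamma'=\Gamma z^a\Gamma_J^+g\Gamma'$. Hence there are finitely many $g_j$, independent of $a$, such that $\Theta_z^a*\phi$ is supported on $\bigcup_j\Gamma z^ag_j\Gamma'$.

Write $g_j\in u_j\Gamma_Lh_j\Gamma'$, where $u_j\in R^-$ and $h_j$ is one of the chosen representatives. By Lemma 2.2(2), $\Gamma z^ag_j\Gamma'=\Gamma z^ah_j\Gamma'$ for large $a$. By (4.2), convolution with $\xi$ is injective on the span of these double cosets. Since $\xi*\Theta_z^a*\phi=z^a(\xi*\phi)=0$, we get $\Theta_z^a*\phi=0$. ∎

Let $\rho_J$ be the half-sum of the positive roots of $L$. Let $\delta_J^{1/2}$ be the unramified character of $L$ with $\delta_J^{1/2}(t_\lambda)=q^{(\rho-\rho_J)(\lambda)}$. For a representation $\sigma$ of $L$, write $\tilde\sigma=\delta_J^{1/2}\sigma$. We define the smooth representation $r_J(M)$ of $L$ by
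$$\widetilde{r_J(M)}=\mathcal X_J\otimes_{\mathbf H}M.$$

**Corollary 4.2.**

1. *One has $\widetilde{r_J(M)}{}^{\Gamma_L}=M^\Gamma[\Theta_z^{-1}]$. For $\Gamma=K_n$, an element $l\in L_0$ acts as $\mathbb 1_{lK_n}$, and $\mathbb 1_{L_ntL_n}$ acts as $\Theta_t$ for dominant $t$.*
2. *The functor $r_J$ is exact, and $M$ is negligible if and only if $r_J(M)=0$ for all spherical $J$.*
3. *If $J$ is minimal with $r_J(M)\ne0$, then $r_J(M)$ is cuspidal.*

*Proof.* Assertion (1) follows from Proposition 4.1 and (4.1), and it implies (2). For (3), let $t_\lambda$ be $L$-dominant and noncentral in $L$. For large $a$, the element $t=t_\lambda z^a$ is dominant, and its type is strictly contained in $J$. By minimality, $\Theta_t$ is locally nilpotent on $M^{K_n}$. Now apply (1) and (R3). ∎

By the Cartan decomposition, the elements $l\in L_0$, the $\mathbb 1_{L_ntL_n}$ with $t$ dominant, and $z^{-1}$ generate $\mathcal H(L,L_n)$. So (1) determines the action of this algebra.

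### 4.3 Parabolic induction

For a smooth representation $\sigma$ of $L$, set $i_J(\sigma)=\mathcal Y_J\otimes_L\tilde\sigma$. Integration over $L$ identifies $i_J(\sigma)^\Gamma$ with the space of functions $f:\Gamma\backslash G\to\sigma$ such that

- $f(gp)=\tilde\sigma(p)^{-1}f(g)$ for $p\in P_J^+$, where $R^+$ acts trivially;
- $f$ is supported on finitely many double cosets $\Gamma gP_J^+$.

The algebra $\mathbf H$ acts by convolution. This description shows that $i_J$ is exact, and that $i_\emptyset(\chi)=i_J(\mathrm{Ind}_{B^+\cap L}^L\chi)$, with normalized induction in $L$.

For $v\in\sigma^{L_n}$, let $f_v$ be the function supported on $K_nP_J^+$ with $f_v(1)=v$. By (4.1), $\Theta_zf_v=f_{\tilde\sigma(z)v}$. Hence $i_J(\sigma)$ is not negligible when $\sigma\ne0$.

**Lemma 4.3.** *Let $\sigma$ have finite length. Then $i_J(\sigma)$ is locally finite. For every locally finite module $M$,*
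$$\mathrm{Hom}_{\mathbf H}(i_J(\sigma),M)\simeq\mathrm{Hom}_L(\sigma,r_J(M)).$$
*If $\varphi$ corresponds to $j$, then $r_J(\mathrm{Im}\,\varphi)$ contains $j(\sigma)$.*

*Proof.* For dominant $t$ we have $K_ntK_n=K_ntU_n^+$. So $\Theta_t$ preserves the functions supported on $K_nB^+n_wP_J^+$. If $w=s_1\cdots s_k$ is reduced, then
$$B^+n_wB^+\subset P^+_{\{s_1\}}\cdots P^+_{\{s_k\}}=(L_{\{s_1\}})_0\cdots(L_{\{s_k\}})_0\,B^+.$$
Hence $K_nB^+n_wP^+_J$ consists of finitely many double cosets. Since $\sigma$ is admissible, local finiteness follows.

Choose $n$ such that $\sigma^{L_n}$ generates $\sigma$. By (R2),
$$i_J(\sigma)=\mathcal Y_J^{L_n}\otimes_{\mathcal H(L,L_n)}\tilde\sigma^{L_n}.$$
In particular the $f_v$ generate $i_J(\sigma)$. By Proposition 4.1 and (4.1), a morphism to $M$ is the same as a linear map $s:\tilde\sigma^{L_n}\to M^{K_n}$ that intertwines $l$ with $\mathbb 1_{lK_n}$ and $\mathbb 1_{L_ntL_n}$ with $\Theta_t$. The morphism attached to $s$ is $(\phi*\eta)z^{-a}\otimes v\mapsto\phi\,s(z^{-a}v)$.

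Any such $s$ takes its values in the sum $M_*$ of the generalized eigenspaces of $\Theta_z$ with nonzero eigenvalue. The operators above commute with $\Theta_z$, so they preserve $M_*$. Since $M$ is locally finite, $M_*\simeq M^{K_n}[\Theta_z^{-1}]$. We conclude with Corollary 4.2(1) and (R2). ∎

## 5 Iwahori-fixed vectors

For a module $M$, set $\mathcal F(M)={}^{\mathrm{BL}}\mathcal H\otimes_{\mathcal H}M^{K_I}$. We show that this functor gives the Borel-Casselman equivalence.

By (F), $\mathcal F(M)=\mathbb C[Y]\otimes_{\mathbb C[Y^+]}M^{K_I}$. For spherical dominant $\lambda$, we have $\mathbb C[Y]=\mathbb C[Y^+][Z^{-\lambda}]$, because $\lambda$ is interior to the Tits cone. So $\mathcal F$ is exact, and Corollary 4.2 gives an isomorphism of vector spaces
$$\mathcal F(M)\simeq r_J(M)^{K_I\cap L_J}\qquad\text{for every spherical }J.\tag{5.1}$$

**Theorem 5.1.** *For a module $M$, the following conditions are equivalent:*

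1. *$M/\mathbf HM^{K_I}$ is negligible;*
2. *for every spherical $J$, $r_J(M)$ is generated by its Iwahori-fixed vectors.*

*These modules form a Serre subcategory of $\mathrm{Rep}(G)$. The functor $\mathcal F$ is an equivalence from it onto the category of ${}^{\mathrm{BL}}\mathcal H$-modules.*

*Proof.* Let $\mathscr B$ be the class of modules satisfying (2). By (R1) and the exactness of $r_J$, it is a Serre subcategory. It is stable under direct sums and contains the negligible modules.

By (D), $G$ is the union of the $P_J^-n_wK_I$, with $w$ minimal in $W_Jw$. Hence the functions $\mathbb 1_{R_J^-n_wK_I}$ generate $\mathcal X_J\otimes_{\mathbf H}\mathbf He_{K_I}=\mathcal X_J(K_I)$ under $L_J$. As $w^{-1}\Pi_J$ consists of positive roots, each of them is fixed by $K_I\cap L_J$. So $\mathbf He_{K_I}\in\mathscr B$, and therefore $\mathbf HM^{K_I}\in\mathscr B$ for every $M$. This proves that (1) implies (2).

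By (5.1), a module of $\mathscr B$ killed by $\mathcal F$ is negligible. Applying this to $M/\mathbf HM^{K_I}$ shows that (2) implies (1).

For a ${}^{\mathrm{BL}}\mathcal H$-module $N$, set $\mathcal E(N)=\mathbf He_{K_I}\otimes_{\mathcal H}N\in\mathscr B$. Then $\mathcal F\mathcal E(N)=\mathbb C[Y]\otimes_{\mathbb C[Y^+]}N=N$. For $M\in\mathscr B$, consider the natural maps
$$M\longleftarrow\mathbf He_{K_I}\otimes_{\mathcal H}M^{K_I}\longrightarrow\mathcal E\mathcal F(M).$$
Both become isomorphisms after applying $\mathcal F$. Their kernels and cokernels lie in $\mathscr B$, so they are negligible. Thus $\mathcal E$ and $\mathcal F$ are quasi-inverse. ∎

View $\tau\in\mathrm{Hom}(Y,\mathbb C^*)$ as the unramified character $t_\lambda\mapsto\tau(\lambda)$ of $T$. Recall that $I_\tau={}^{\mathrm{BL}}\mathcal H\otimes_{\mathbb C[Y]}\tau$.

**Corollary 5.2.** *The functor $\mathcal F$ induces a bijection from the simple objects $M$ of $\mathrm{Rep}(G)$ with $\mathcal F(M)\ne0$ to the simple ${}^{\mathrm{BL}}\mathcal H$-modules, up to isomorphism. It maps $i_\emptyset(\tau)$ to $I_\tau$ and identifies their lattices of subobjects.*

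*Proof.* If $M$ is simple and $\mathcal F(M)\ne0$, then $\mathbf HM^{K_I}$ is not negligible, so $M\in\mathscr B$. This gives the bijection.

Proposition 4.1 for $\Gamma=K_I$ and $J=\emptyset$, together with (4.1) and (F), gives $i_\emptyset(\tau)=\mathbf He_{K_I}\otimes_{\mathbb C[Y^{++}]}\tau$. This module lies in $\mathscr B$. Its image under $\mathcal F$ is ${}^{\mathrm{BL}}\mathcal H\otimes_{\mathbb C[Y^{++}]}\tau$, which is $I_\tau$ because $\mathbb C[Y]$ is a localization of $\mathbb C[Y^{++}]$. ∎

## 6 Cuspidal support and irreducibility of principal series

We first bound the Jacquet modules of an induced module. Theorems 3 and 4 then follow.

### 6.1 A geometric lemma

Let $J,J'$ be spherical. Write $L=L_J$, $P=P_J^+$ and $L'=L_{J'}$. Fix a dominant $z'=t_{\lambda'}$ of type $J'$, and a dominant weight $\Lambda_J$ whose stabilizer is $W_J$. We call $w\in W$ *minimal* if it is minimal in $W_{J'}wW_J$. In that case all roots of $U_w$ are positive on $\lambda'$.

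For $g\in G$ and dominant $\Lambda$, rescale $gv_\Lambda$ to a primitive vector of $V(\Lambda)_{\mathcal O}$ and reduce it modulo $\varpi$. Call the result the *reduction* of $gv_\Lambda$. By Lemma 2.1(3), $g\in U_0^-K_1n_{w'}B^+$ for some $w'$. Then $w'\Lambda$ occurs in the reduction, and all the other weights occurring there are lower.

Let $d(g)$ be the minimum of $(\Lambda_J-\mu)(\lambda')$ over the weights $\mu$ in the reduction of $gv_{\Lambda_J}$. Thus $d(g)=(\Lambda_J-w'\Lambda_J)(\lambda')\geq0$. The function $d$ is invariant under $P$ on the right, and under $K_1$, $U_0^-$ and $L'_0$ on the left.

**Lemma 6.1.** *Let $x\in U_w$. Then $d(xn_w)\le d(n_w)$. If $w$ is minimal and equality holds, then $x\in U_{w,1}$.*

*Proof.* Let $w'$ be attached to $xn_w$ as above. Every weight of $xn_wv_\Lambda$ is $w\Lambda$ plus a sum of roots of $U_w$. This applies to $w'\Lambda$, and gives the inequality.

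Suppose that $w$ is minimal and that equality holds. Then $w'\Lambda_J=w\Lambda_J$, so $w'\in wW_J$. Hence $w'\ge w$, and $w'\Lambda\le w\Lambda$ for every dominant $\Lambda$. So $w\Lambda$ is the only weight in the reduction of $xn_wv_\Lambda$. Since the coefficient of $n_wv_\Lambda$ is $1$, we get $n_w^{-1}xn_wv_\Lambda\equiv v_\Lambda$ modulo $\varpi$, for every $\Lambda$. By (C), $n_w^{-1}xn_w\in U_1^-$. ∎

If $w\Pi_J=\Pi_{J'}$, write $w\sigma$ for the representation $m\mapsto\sigma(n_w^{-1}mn_w)$ of $L'$.

**Proposition 6.2.** *Let $\sigma$ be irreducible and cuspidal, and let $n\ge1$. The $L'_n$-fixed vectors of the cuspidal part of $r_{J'}(i_J(\sigma))$ have an exhaustive increasing filtration by $\mathcal H(L',L'_n)$-submodules, whose $d$-th graded piece is a quotient of*
$$\bigoplus_{w\Pi_J=\Pi_{J'},\ d(n_w)=d}(w\sigma)^{L'_n}.$$

*Proof.* **Step 1: the filtration.** Let $E_d\subset i_J(\sigma)^{K_n}$ consist of the functions supported where $d(g)\le d$. It is stable under $L'_0$.

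Let $g\in U_0^-K_1n_wB^+$ and let $t$ be dominant. Since $U_0^-K_1=U_0^-T_1U_1^+$, we have $tK_ng\subset U_0^-U_wn_wB^+$. By Lemma 6.1, $E_d$ is therefore stable under $\Theta_t$. By Corollary 4.2, the modules
$$\mathrm{gr}_d=(E_d/E_{d-1})[\Theta_{z'}^{-1}]$$
are the graded pieces of a filtration of $\widetilde{r_{J'}(i_J(\sigma))}{}^{L'_n}$.

**Step 2: generators.** By Lemma 2.1, $G$ is the union of the sets $L'_0R^-_{J',0}U_{w,1}n_wP$ with $w$ minimal. The group $R_{J',0}^-$ acts trivially on $\mathrm{gr}_d$, because $\Theta_{z'}^n*\mathbb 1_{uK_n}=\Theta_{z'}^n$ for $u$ in this group. So $\mathrm{gr}_d$ is generated by the functions supported on one coset $K_nxn_wP$, where $w$ is minimal, $d(n_w)=d$ and $x\in U_{w,1}$.

Let $f$ be such a function. For dominant $t$, Lemma 2.1(2) gives
$$\mathrm{supp}(\Theta_tf)\subset K_ntU_n^+xn_wP=K_n\,(t\,xU_{w,n}\,t^{-1})\,n_wP.\tag{6.1}$$
Take $t=z'^n$, so that $t^{-1}U_{w,1}t\subset U_{w,n}$. If $x\notin U_{w,n}$, the set in parentheses does not meet $U_{w,1}$. By Lemma 6.1, $\Theta_tf\in E_{d-1}$, so $f=0$ in $\mathrm{gr}_d$.

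Hence $\mathrm{gr}_d$ is generated by the functions $f_{w,v}$ supported on $K_nn_wP$ with value $v\in\sigma^{L_n}$ at $n_w$. By (6.1) and the same argument, $\Theta_tf_{w,v}=f_{w,v'}$ in $\mathrm{gr}_d$ for every dominant $t$, where $v'=(\Theta_tf_{w,v})(n_w)$.

**Step 3: computation of $v'$.** Let $t=t_\lambda$ and $t'=t_{w^{-1}\lambda}$. Since $w$ is minimal, $t'$ is $L$-dominant. We have
$$v'=\sum_{u\in U_n^-/tU_n^-t^{-1}}f_{w,v}(t^{-1}u^{-1}n_w).$$
Let $Z$ be the product of the finitely many $U_\alpha$ with $\alpha<0$ and $w^{-1}\alpha\in\Phi_+\cup\Phi_J$, and set $Z_n=Z\cap K_n$. By Lemma 2.1(2), applied to $w$ and then to $w_J$, we can write $u=u_1u_2$ with $u_1\in Z_n$ and $u_2\in U_n^-\cap n_wR_J^-n_w^{-1}$. Then
$$t^{-1}u^{-1}n_w=(t^{-1}u_2^{-1}t)\,n_w\,p^{-1},\qquad p=n_w^{-1}u_1tn_w\in P.$$
Since $R_J^-\cap K_nP=R_{J,n}^-$, this lies in $K_nn_wP$ if and only if $u_2\in tK_nt^{-1}$. So $v'$ is the sum of the $\tilde\sigma(p)v$ over $u_1\in Z_n/tZ_nt^{-1}$.

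The group $n_w^{-1}Zn_w$ is the semidirect product of $U^-\cap L$ and a subgroup of $R_J^+$. The roots $\alpha<0$ with $w^{-1}\alpha>0$ add up to $w\rho-\rho$. Therefore
$$v'=q^{(\rho-w\rho)(\lambda)}\,\tilde\sigma(\mathbb 1_{L_nt'L_n})\,v.\tag{6.2}$$

**Step 4: conclusion.** There are three cases.

If $w\Phi_J\not\subset\Phi_{J'}$, take $t=z'^a$. Then $t'$ is not central in $L$. By (R3), $v'=0$ for large $a$, so $f_{w,v}=0$ in $\mathrm{gr}_d$.

Otherwise $w\Pi_J\subset\Pi_{J'}$, because $w$ is minimal. If this inclusion is strict, take a dominant $t$ whose type corresponds to $w\Pi_J$. Then $t'$ is central in $L$, while $t$ is not central in $L'$. By (6.2), $f_{w,v}$ is an eigenvector of $\mathbb 1_{L'_ntL'_n}$ with nonzero eigenvalue, or is zero. By (R3), its cuspidal component vanishes.

Finally, suppose $w\Pi_J=\Pi_{J'}$. Then $w\rho_J=\rho_{J'}$, so $q^{(\rho-w\rho)(\lambda)}\delta_J^{1/2}(t')=\delta_{J'}^{1/2}(t)$. The map $v\mapsto f_{w,v}$ commutes with $L'_0$. By (6.2), it is an $\mathcal H(L',L'_n)$-morphism from $\widetilde{w\sigma}{}^{L_n'}$ to $\mathrm{gr}_d$. ∎

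### 6.2 Cuspidal support

A *cuspidal pair* $(J,\sigma)$ consists of a spherical $J$ and an irreducible cuspidal representation $\sigma$ of $L_J$. We say that $(J,\sigma)$ and $(J',w\sigma)$ are *conjugate* when $w\Pi_J=\Pi_{J'}$.

The *support* of a module $M$ is the set of classes of the cuspidal pairs $(J,\sigma)$ such that $\sigma$ is a subquotient of $r_J(M)$. By Corollary 4.2, it depends only on the object of $\mathrm{Rep}(G)$, and it is empty exactly when $M$ is negligible. By Proposition 6.2, the support of $i_J(\sigma)$ is the class of $(J,\sigma)$.

**Theorem 6.3.**

1. *Every locally finite module is, in $\mathrm{Rep}(G)$, a direct sum $\bigoplus_{\mathfrak c}M_{\mathfrak c}$ over the conjugacy classes $\mathfrak c$ of cuspidal pairs, where $M_{\mathfrak c}$ has support contained in $\{\mathfrak c\}$. This decomposition is unique.*
2. *A locally finite module that is simple in $\mathrm{Rep}(G)$ is a quotient there of $i_J(\sigma)$, for a cuspidal pair $(J,\sigma)$ which is unique up to conjugacy. Every class of cuspidal pairs arises in this way.*

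*Proof.* Let $M$ be locally finite. By Corollary 4.2(1), the center of $L_J$ acts locally finitely on $r_J(M)$.

(1) Let $M_{\mathfrak c}$ be the sum of the images of all morphisms $i_J(\pi)\to M$, where $\pi$ has finite length and its constituents are cuspidal and belong to $\mathfrak c$. By exactness, its support is contained in $\{\mathfrak c\}$.

For each $\mathfrak c$, the kernel of $\bigoplus M_{\mathfrak c'}\to M$ embeds in $\bigoplus_{\mathfrak c'\ne\mathfrak c}M_{\mathfrak c'}$. So this kernel has empty support. By (R3) and Lemma 4.3, the cuspidal part of $r_J(M)$ is contained in $r_J(\sum M_{\mathfrak c})$. So the cokernel also has empty support. Uniqueness holds because there is no nonzero morphism between objects with disjoint supports.

(2) Let $M$ be simple, and take $J$ minimal with $r_J(M)\ne0$. By Corollary 4.2(3) and (R3), $r_J(M)$ contains an irreducible cuspidal representation $\sigma$. Lemma 4.3 gives a morphism $i_J(\sigma)\to M$ with non-negligible image, hence an epimorphism in $\mathrm{Rep}(G)$. The class of $(J,\sigma)$ is then the support of $M$, which proves uniqueness.

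Conversely, let $(J,\sigma)$ be a cuspidal pair and let $0\ne v\in\sigma^{L_n}$. Since $\sigma^{L_n}$ is a simple module, $f_v$ generates $i_J(\sigma)$. A submodule maximal among those not containing $f_v$ thus has a simple quotient. This quotient is not negligible, because $f_v$ is an eigenvector of $\Theta_z$ with nonzero eigenvalue. ∎

### 6.3 An irreducibility criterion

A smooth character $\chi$ of $T$ is *regular* if its stabilizer in $W$ is trivial.

**Theorem 6.4.** *The principal series $i_\emptyset(\chi)$ is simple in $\mathrm{Rep}(G)$ if and only if:*

1. *$\chi\circ\alpha^\vee\ne|\cdot|$ for every real coroot $\alpha^\vee$;*
2. *$\mathrm{End}_{\mathbf H}(i_\emptyset(\chi))=\mathbb C$.*

*Condition (2) holds when $\chi$ is regular.*

*Proof.* We induce in stages through $L_{\{s\}}$, for $s\in\mathscr S$, and use (R4). If $\chi\circ\alpha_s^\vee\ne|\cdot|^{\pm1}$, then $i_\emptyset(\chi)\simeq i_\emptyset(s\chi)$. Otherwise $i_\emptyset(\chi)$ is not simple, because $i_{\{s\}}$ is exact and sends nonzero representations to non-negligible modules.

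If (1) fails, choose $w$ of minimal length such that $(w\chi)\circ\alpha_s^\vee=|\cdot|^{\pm1}$ for some $s$. Following a reduced expression of $w$ gives $i_\emptyset(\chi)\simeq i_\emptyset(w\chi)$, which is not simple. If (1) holds, the same argument gives $i_\emptyset(\chi)\simeq i_\emptyset(w\chi)$ for every $w$.

Suppose that $i_\emptyset(\chi)$ is simple. Its endomorphism algebra in $\mathrm{Rep}(G)$ is a division algebra. It acts on the nonzero space $r_\emptyset(i_\emptyset(\chi))$, which has countable dimension by Proposition 6.2. A division algebra of countable dimension over $\mathbb C$ equals $\mathbb C$. By Lemma 4.3, a nonzero $\mathbf H$-endomorphism has non-negligible image, so it remains nonzero in $\mathrm{Rep}(G)$. This proves (2).

Conversely, assume (1) and (2), and let $M\subset i_\emptyset(\chi)$ be a non-negligible submodule. Its support is the class of $(\emptyset,\chi)$. As $M$ is locally finite, $r_\emptyset(M)$ contains an eigenvector of $T$, whose character is some $w\chi$. Lemma 4.3 gives a nonzero morphism $i_\emptyset(w\chi)\to M\subset i_\emptyset(\chi)$. Since $i_\emptyset(w\chi)\simeq i_\emptyset(\chi)$, condition (2) shows that the composite is an isomorphism. Hence $M=i_\emptyset(\chi)$.

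Finally, $\mathrm{End}_{\mathbf H}(i_\emptyset(\chi))=\mathrm{Hom}_T(\chi,r_\emptyset(i_\emptyset(\chi)))$ by Lemma 4.3. If $\chi$ is regular, Proposition 6.2 shows that this space has dimension at most one. ∎
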